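\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Griff}{Griff}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fB}{\mathfrak{B}}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem*{theoremA}{Theorem A}
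\newtheorem*{theoremB}{Theorem B}

\title{Chow groups of abelian threefolds modulo a prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $\CH^2(A)/p$ is infinite for every abelian threefold $A$ over an algebraically closed field of characteristic zero and every prime $p$. We also construct, for every $p$, a smooth projective variety over $\Qb$ whose Chow and Griffiths groups have infinite $p$-torsion. Both results come from a nonvanishing theorem for the $p$-adic Ceresa classes of the Jacobians in an isogeny class.
\end{abstract}

\maketitle

\section{Introduction}

Ceresa \cite{Ceresa} proved that a very general curve $C$ of genus at least $3$ is not algebraically equivalent to its negative $C^-$ in its Jacobian. This can fail for a particular curve, and it always fails for a hyperelliptic one. One way to study a particular curve is through its reduction. Corey \cite{Corey} found the excluded minors, $K_4$ and $L_3$, for tropical curves with hyperelliptic Jacobian, and sufficiently complicated reduction graphs certify that Ceresa classes are nonzero in Galois cohomology \cite{CEL, SS}. These arguments do not apply when the Jacobian has good reduction everywhere. We ask what Ceresa cycles contribute to the Chow group of an abelian variety about which nothing is assumed.

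An abelian threefold $A$ carries many such cycles, because it is isogenous to infinitely many Jacobians. For very general $A$, Nori \cite{Nori} showed that they span a group of infinite rank modulo algebraic equivalence. It is harder to show that they are not divisible, since the intermediate Jacobian is a divisible group. Building on Bloch and Esnault \cite{BE}, Schoen \cite{Schoen02} gave the first variety over $\C$ with $\CH^2/p$ infinite: the cube of the Fermat cubic curve, for $p\equiv 1 \bmod 3$. Scavia \cite{Scavia} extended this example to all $p>5$. For very general $A$, the group $\CH^2(A)/p$ is infinite for almost all $p$ by Rosenschon and Srinivas \cite{RS}, and for all $p$ by Totaro \cite{Totaro}. We show that no hypothesis on $A$ or $p$ is needed.

\begin{theoremA}
Let $A$ be an abelian threefold over an algebraically closed field of characteristic zero. Then $\CH^2(A)/p$ is infinite for every prime $p$.
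\end{theoremA}

\noindent This includes all hyperelliptic Jacobians of dimension $3$ and all products of three elliptic curves. For $p\le 5$ we know of no earlier example over $\Qb$. Theorem~\ref{thm:modp} extends the result to higher dimensions.

Complex varieties can also have infinite $p$-torsion in their Chow groups \cite{Schoen00, Totaro} and in their Griffiths groups \cite{Schreieder, Alexandrou}. All the constructions known to us use a factor with transcendental moduli. Our second result is that this phenomenon already occurs over $\Qb$.

\begin{theoremB}
For every prime $p$ there is a smooth projective sixfold $X$ over $\Qb$ such that $\CH^3(X)[p]$ and $\Griff^3(X)[p]$ are infinite.
\end{theoremB}

Over a number field there is no direction in which to deform $A$, and we use ramification at $p$ in its place. Along a suitable chain of $p$-power isogenies, the Hodge--Tate decomposition degenerates relative to the integral Tate module. We show that this degeneration is governed by a large tangent vector to the moduli space, of rank almost one. The infinitesimal invariant of Collino and Pirola \cite{CP}, evaluated on this vector, then prevents the Ceresa class from splitting.

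Several ingredients are borrowed. The cycles are those of Nori, and the passage from Galois cohomology to indivisibility is due to Bloch and Esnault. The link between Hodge--Tate theory and Kodaira--Spencer maps goes back to Faltings; we use the form in \cite{Scholze, LZ}, see also \cite{Pan}. Letting Galois elements act as Hecke correspondences is familiar from the study of Heegner points \cite{CV}. Multiplying cycles by a torsion line bundle is the construction of \cite{Schreieder, Alexandrou}.

Section~\ref{sec:prelim} collects what we need on Abel--Jacobi classes and Hodge--Tate theory. In Section~\ref{sec:pairs} we compare the Ceresa classes of two isogenous Jacobians and prove the nonvanishing result, Theorem~\ref{thm:nonvanishing}. We deduce Theorems A and B from it in Section~\ref{sec:div}.

\section{Preliminaries}
\label{sec:prelim}

Fix a prime $p$ and a generator of $\Z_p(1)$. We regard $\Qb$ as a subfield of $\C$ and fix an embedding $\iota:\Qb\to\C_p$. The absolute value on $\C_p$ satisfies $|p|=1/p$, and $O$ is its ring of integers. For a number field $L$, write $G_L$ for its absolute Galois group and $\widehat L$ for its completion at $\iota$.

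Unless stated otherwise, $A$ is a polarized abelian threefold over a number field $K$. Chow groups and cohomology groups of varieties are taken over $\Qb$. Recall that algebraically trivial cycles form a divisible subgroup of the Chow group.

\subsection{Abel--Jacobi classes}
Set
\[
H=H^3(A,\Z_p(2))=\bigl(\textstyle\bigwedge^3T_pA\bigr)(-1).
\]
Let $w$ be a homologically trivial $1$-cycle on $A$ with support $Z$, defined over a finite extension $L$ of $K$. Pulling back the exact sequence
\[
0\to H\to H^3(A\setminus Z,\Z_p(2))\to H^4_Z(A,\Z_p(2))\to H^4(A,\Z_p(2))
\]
along the class $[w]$ gives an extension $E_w$ of $\Z_p$ by $H$. Its class is the \textit{Abel--Jacobi class} $\AJ(w)\in H^1(L,H)$. This class is additive in $w$ and commutes with pushforward, see \cite[\S9]{Jannsen}. Its image in $H^1(L,H/p^s)$ is the class of the torsor of lifts of $[w]$ to $H^3(A\setminus Z,\Z/p^s(2))$.

\subsection{Lattices and Ceresa cycles}
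Let $\psi$ be the polarization form on $H_1(A(\C),\Q)$, and fix a lattice $\Lambda_0$ that is self-dual for $\psi$. Every self-dual lattice $\Lambda$ defines a principally polarized abelian variety $A_\Lambda$ over $\Qb$ with a quasi-isogeny to $A$. We use this quasi-isogeny to identify Lie algebras and rational Tate modules. The group $G_K$ permutes the self-dual lattices through its action on the adelic Tate module, and $\sigma A_\Lambda=A_{\sigma\Lambda}$.

Let $\ell$ be any prime and $a\in\Lambda_0\otimes\Z_\ell$ a primitive vector. Choose $a'\in\Lambda_0\otimes\Z_\ell$ with $\psi(a,a')=1$. We will use the chain of self-dual $\Z_\ell$-lattices
\begin{equation}
\label{eq:chain}
T_n(a)=\ell^{-n}\Z_\ell\, a\oplus\ell^{n}\Z_\ell\, a'\oplus\langle a,a'\rangle^\perp,\qquad n\ge0,
\end{equation}
where the complement is taken in $\Lambda_0\otimes\Z_\ell$.

Suppose $A_\Lambda$ is identified with the Jacobian of a smooth pointed curve $C$. The \textit{Ceresa cycle} is $c=C-C^-$. Modulo algebraic equivalence it does not depend on the base point. If $m\Lambda\subset H_1(A(\C),\Z)$, then multiplication by $m$ is an isogeny $f:A_\Lambda\to A$. We call $f_*c$ a cycle of \textit{Ceresa type} on $A$.

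\subsection{Hodge--Tate projectors}
Let $P$ be the projector of $T_pA\otimes\C_p$ onto the summand $\Lie A\otimes\C_p(1)$ of its Hodge--Tate decomposition at $\iota$. The image and kernel of $P$ are Lagrangian. The decomposition of $H\otimes\C_p$ has the summands
\[
H^0(\Omega^3)\otimes\C_p(-1),\quad H^1(\Omega^2)\otimes\C_p,\quad H^2(\Omega^1)\otimes\C_p(1),\quad H^3(\cO)\otimes\C_p(2).
\]
On any Hodge--Tate representation, write $\Pi$ for the projector onto the $\C_p(2)$-isotypic part. On $H\otimes\C_p$ it equals $\bigwedge^3P$ and has rank one. A submodule $N\subset H$ is \textit{negligible} if it is $G_K$-stable and $\Pi(N)=0$.

\begin{lemma}
\label{lem:symmetry}
Let $N\subset H$ be a $G_K$-stable submodule. Suppose that, at every embedding $\tau:\Qb\to\C_p$, the Hodge--Tate decomposition of $N\otimes\C_p$ has no summand $\C_p(-1)$. Then $N$ is negligible.
\end{lemma}

\begin{proof}
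The Tate conjecture holds for $A\times A$. Indeed, its Hodge classes are polynomials in divisor classes \cite[Theorem~0.1]{MZ}, and the Mumford--Tate conjecture is known for simple abelian varieties of dimension at most $3$ and for their products, see \cite{Chi, Commelin}. Also $H\otimes\Q_p$ is semisimple by Faltings' theorem. So $N\otimes\Q_p$ is the image of some $\epsilon\in\mathcal R\otimes\Q_p$, where $\mathcal R$ is the $\Q$-algebra of endomorphisms of $H^3(A(\C),\Q)$ induced by algebraic correspondences.

The algebra $\mathcal R$ acts on the lines $H^0(\Omega^3)$ and $H^3(\cO)$ by characters $\chi,\chi':\mathcal R\to\Qb$. These are complex conjugate, so they have the same kernel. By hypothesis, the image of $\epsilon$ in $\chi(\mathcal R)\otimes\Q_p$ is killed by every homomorphism to $\C_p$. Hence $\epsilon$ lies in $\ker\chi\otimes\Q_p=\ker\chi'\otimes\Q_p$, and $\Pi\epsilon=0$.
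\end{proof}

\begin{lemma}
\label{lem:exponent}
Let $k$ be a finite extension of $\Q_p$ and $j\ge0$. There is an integer $b$ such that $p^b$ kills $H^1(k',O(2))$ for every finite extension $k'/k$ whose different contains $p^j$.
\end{lemma}

\begin{proof}
By \cite{Tate}, $H^0(k,\C_p(2))=H^1(k,\C_p(2))=0$. So the coboundary map is a continuous bijection from $\C_p(2)$ to the Banach space of cocycles. By the open mapping theorem, some $p^{b_0}$ kills $H^1(k,O(2))$. The module $\cO_{k'}\otimes_{\cO_k}O$ is a sum of copies of $O$. It embeds in the induced module $\prod_{k'\to\C_p}O$, with cokernel killed by $p^j$. By Shapiro's lemma we may take $b=b_0+j$.
\end{proof}

\subsection{Bounded sets}
Let $X$ be a variety over $\Q_p$. A subset of $X(\C_p)$ is \textit{bounded} if it lies in finitely many affinoid open subsets of $X^{\mathrm{an}}$. Images of bounded sets are bounded, as are their preimages under proper maps. If $X'\to X$ is \'etale and surjective, then every bounded set in $X$ is the image of a bounded set in $X'$, because the map of adic spaces is open.

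Over a bounded set we give a vector bundle the sup norms coming from finitely many affinoid trivializations. The norm of a nowhere vanishing section is then bounded below. We write $x\ll y$ or $x=O(y)$ if $|x|$ is at most a constant times $|y|$, and $x\asymp y$ if $x\ll y\ll x$.

\begin{lemma}
\label{lem:bounded}
Let $q\ne p$ be a prime. There is a bounded subset $\fB$ of the moduli space of principally polarized abelian threefolds such that every self-dual lattice $\Lambda$ can be altered at $q$ to a self-dual lattice with $A_\Lambda\in\fB$.
\end{lemma}

\begin{proof}
A principally polarized abelian threefold over $\Qb_p$ has a Raynaud uniformization $G/X$, and the monodromy pairing is a positive definite form on the lattice $X$. Let $\fB$ be the set where $X$ is generated by vectors on which this form is at most $1$. This includes the case $X=0$ of good reduction.

In rank at most $3$, the form can be written as $\sum_e l_e\lambda_e^2$, where the $\lambda_e$ are at most six nonzero integral linear forms whose squares span a cone of the perfect cone decomposition. The $l_e$ are the edge lengths of a tropical curve whose graph is a minor of $K_4$. On the corresponding toroidal compactification over $\Z_p$, a local equation of the boundary has valuation proportional to $\sum l_e$ \cite[Chapter~IV]{FC}. On $\fB$ we have $l_e\le1$ for all $e$. Since the compactification is proper, $\fB$ is bounded.

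Now take the uniformization of $A_\Lambda$. Write $\Lambda\otimes\Z_q=W\oplus W'\oplus(W\oplus W')^\perp$, where $W$ is the Tate module of the torus in $G$, and $W'$ is isotropic and maps isomorphically to $X\otimes\Z_q$. Replacing $W$ and $W'$ by $q^kW$ and $q^{-k}W'$ replaces $X$ by $q^{-k}X$. It does not change the form on $X\otimes\Q$. For large $k$ the result lies in $\fB$.
\end{proof}

\subsection{Hodge--Tate decompositions in families}
\label{sec:families}
Let $Y$ be a smooth variety over $\Q_p$, and $\LL$ a local system of free $\Z_p$-modules on $Y$ that is de Rham in the sense of \cite{Scholze}. Thus there is a filtered vector bundle with connection $D$ and an isomorphism
\begin{equation}
\label{eq:dR}
\LL\otimes\cO\mathbb B_{\mathrm{dR}}\cong D\otimes\cO\mathbb B_{\mathrm{dR}}
\end{equation}
that respects filtrations and connections. Let $\cE=\bigoplus\cE^i$ be the graded bundle of $D$. The connection induces commuting maps $\theta(\xi):\cE^i\to\cE^{i-1}$, linear in the tangent vector $\xi$. The isomorphism \eqref{eq:dR} is compatible with pullback \cite[Theorem~3.9]{LZ}. At a point $y\in Y(\Qb_p)$ it gives the Hodge--Tate decomposition
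\[
\varphi_y:\LL_y\otimes\C_p\to\textstyle\bigoplus_i\cE^i_y\otimes\C_p(-i)=\cE_y\otimes\C_p .
\]

If $\LL$ is the cohomology of a smooth proper $Y$-scheme $X$, then $D$ is the Gauss--Manin bundle with its Hodge filtration \cite[Theorem~8.8]{Scholze}. The same holds for the relative cohomology of a morphism $Z\to X$ of smooth proper $Y$-schemes. Indeed, \eqref{eq:dR} is induced by the maps from the constant sheaf and from the de Rham complex of $X$ to the de Rham complex of $\cO\mathbb B_{\mathrm{dR}}$. These maps of complexes are natural in $X$, so they pass to mapping cones. One concludes by the five lemma and the strictness of the Hodge filtration.

Give $\LL_y\otimes\C_p$ the norm with unit ball $\LL_y\otimes O$. The maps $\varphi_y$ need not be uniformly bounded on a bounded set, but a single tangent vector accounts for the failure.

\begin{proposition}
\label{prop:orbit}
For $y$ in a bounded subset of $Y(\Qb_p)$, there is a tangent vector $\xi_y$ at $y$, with coefficients in $\C_p$, such that
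\[
\varphi_y=\exp(\theta(\xi_y))\,\beta_y,\qquad \|\beta_y\|\ll1,\qquad\|\beta_y^{-1}\|\ll1 .
\]
The constants do not depend on $y$.
\end{proposition}

\begin{proof}
We may assume that the set lies in an affinoid $U$ on which $\cE$ is free and which has a standard \'etale map to a torus, with coordinates $x_1,\dots,x_d$. Let $\widetilde U$ be the affinoid perfectoid cover of $U_{\C_p}$ obtained by extracting all $p$-power roots of the $x_i$ and trivializing $\LL$. On $\widetilde U$ we have
\[
\operatorname{gr}^0\cO\mathbb B_{\mathrm{dR}}=\widehat\cO[V_1,\dots,V_d],\qquad V_i=t^{-1}\log([x_i^\flat]/x_i),
\]
and $x_i\partial/\partial x_i$ acts as $-\partial/\partial V_i$ up to the Tate twist. See \cite[Corollary~6.15]{Scholze} and \cite[\S2]{LZ}.

The graded piece of degree zero of \eqref{eq:dR} is therefore an invertible matrix $\Phi(V)$ over $\widehat\cO(\widetilde U)[V]$. Compatibility with connections says that $\partial\Phi/\partial V_i=\theta_i\Phi$, where $\theta_i=\theta(x_i\partial/\partial x_i)$. Hence
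\[
\Phi(V)=\exp\Bigl(\sum V_i\theta_i\Bigr)\Phi(0).
\]
The entries of $\Phi(0)^{\pm1}$ lie in the Banach algebra $\widehat\cO(\widetilde U)$, so they are bounded functions. Pulling back along a lift of $y$ to $\widetilde U$ sends each $V_i$ to some $\xi_i\in\C_p$ and sends $\Phi(V)$ to $\varphi_y$. Take $\xi_y=\sum\xi_i\,x_i\partial/\partial x_i$, and let $\beta_y$ be the value of $\Phi(0)$.
\end{proof}

\section{Isogenous Jacobians and their Ceresa classes}
\label{sec:pairs}

Fix primes $\ell$ and $q$ so that $p,q,\ell$ are distinct. Consider quasi-isogenies $\phi:B\dashrightarrow B'$ of principally polarized abelian threefolds that preserve the polarizations, such that $\ell^2\phi$ is an isogeny and $\phi$ is not an isomorphism. Let $M$ be their moduli space over $\Q$, with a full level $3$ structure on $B$. It is finite \'etale over the moduli space of $B$, so its tangent space is $\Sym^2\Lie B$. We use $\phi$ to identify the Lie algebras and the $p$-adic Tate modules of $B$ and $B'$.

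Choose a dense open $M^\circ\subset M$ and a finite \'etale surjection $Y\to M^\circ$ over which there are smooth pointed non-hyperelliptic curves $C,C'$ and polarized isomorphisms $\Jac C\cong B$ and $\Jac C'\cong B'$. By the Torelli theorem each isomorphism is unique up to sign and automorphisms of the curve. We arrange that all four choices of sign occur in every fiber of $Y\to M^\circ$.

Let $c$ and $c'$ be the two Ceresa cycles. By Poincar\'e duality, $E_c$ is a submodule of the relative homology $H_3(B,C\sqcup C^-)(-1)$, so it forms a local system on $Y$ to which Section~\ref{sec:families} applies. The same is true of $E_{c'}$. Let $E$ be their Baer difference. Its stalk $E_y$ is an extension of $\Z_p$ by $H_y=H^3(B_y,\Z_p(2))$ with class
\[
\kappa_y=\AJ(c'_y)-\AJ(c_y).
\]
In the graded bundle $\cE$ of $E$, the piece $\cE^0$ is an extension of $\cO$ by $H^1(\Omega^2_B)$, and the lowest piece is the line $\cE^{-2}=H^3(\cO_B)$. Let $e\in\cE^0_y$ be a lift of $1$, and define a quartic form
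\[
Q_y(v)=\theta(v^2)^2e\in\cE_y^{-2},\qquad v\in\Lie B_y.
\]
On $H_1$ the operator $\theta(v^2)$ has rank at most one and square zero, so it has square zero on $\bigwedge^3H_1$. Thus $Q_y$ does not depend on $e$.

\begin{proposition}
\label{prop:quartic}
The form $Q$ does not vanish identically on any component of $Y_\C$.
\end{proposition}

\begin{proof}
We have $Q=Q_{c'}-Q_c$, where $Q_c$ is defined in the same way from $E_c$. For $E_c$, the map $\xi\mapsto\theta(\xi)e$ represents the Griffiths infinitesimal invariant of $c$. The primitive part of $H^2(\Omega^1_B)$ is identified by $\theta$ with $\operatorname{Hom}(\Sym^2\Lie B,H^3(\cO_B))$. In this way the invariant becomes the quadratic form $\theta(\xi)^2e$, modulo the $2\times2$ minors of $\xi$. In other words, it is the quartic $Q_c$. Collino and Pirola \cite{CP} proved that this quartic is an equation of the canonical model of $C$.

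So $Q_y=0$ implies $C_y\cong C'_y$, and then $B_y\cong B'_y$. At a very general point of a component we have $\operatorname{End}(B_y)=\Z$, so such a polarized isomorphism would be $\pm\phi$. This is excluded by the definition of $M$.
\end{proof}

Let $\cP\to M$ be the bundle of lines in $\Lie B$. Let $\cP^\circ\subset\cP$ consist of the pairs $(x,[v])$ such that $x\in M^\circ$ and $Q_y(v)\neq0$ for every $y$ over $x$. By Proposition~\ref{prop:quartic} it is open and dense.

\begin{lemma}
\label{lem:move}
There is a bounded set $\fB^\circ\subset\cP^\circ(\C_p)$ with the following property. Let $\Lambda\ne\Lambda'$ be self-dual lattices with $\ell^2\Lambda\subset\Lambda'$, and let $[v]$ be a line in $\Lie A\otimes\C_p$. Then one can alter both lattices at $q$, in the same way, so that $(A_\Lambda\dashrightarrow A_{\Lambda'},[v])$ lies in $\fB^\circ$ for some level structure.
\end{lemma}

\begin{proof}
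The space $\cP$ is proper over the moduli space of $B$. By Lemma~\ref{lem:bounded} we may assume that the point lies in a fixed bounded subset $\fB_1$ of $\cP$.

Let $\pi_1,\pi_2:\cP_k\to\cP$ be the Hecke correspondence given by the polarization-preserving quasi-isogenies $\delta$ out of $B$ such that $q^k\delta$ is an isogeny. It transports $\phi$ and the line along $\delta$ and chooses a new level structure. Both projections are finite \'etale.

Each component of $\cP(\C)$ is a quotient of a $\mathbb P^2$-bundle over the Siegel upper half space. The group $\Sp_6(\R)$ acts transitively on this bundle, because $U(3)$ is transitive on $\mathbb P^2$. The Hecke translates of a point contain the image of its orbit under a finite index subgroup of $\Sp_6(\Z[1/q])$, and such a subgroup is dense in $\Sp_6(\R)$. So the increasing Zariski open sets $\pi_1(\pi_2^{-1}\cP^\circ)$ cover $\cP$. One of them therefore equals $\cP$. For this $k$, lift $\fB_1$ to a bounded subset of $\pi_2^{-1}\cP^\circ$, and let $\fB^\circ$ be its image under $\pi_2$.
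\end{proof}

We now choose the chain of $p$-power isogenies. The quadratic form $\psi(Pa,a)$ is nonzero, because the image and kernel of $P$ are complementary Lagrangians. Fix a primitive $a\in\Lambda_0\otimes\Z_p$ with $\psi(Pa,a)\ne0$. Let $v\in\Lie A\otimes\C_p$ be the vector corresponding to $Pa$. We say that $y\in Y(\Qb)$ has \textit{depth $n$} if it lies over a point $x=(A_\Lambda\dashrightarrow A_{\Lambda'})$ with
\[
\Lambda\otimes\Z_p=T_n(a)\qquad\text{and}\qquad(x,[v])\in\fB^\circ .
\]
The points of all depths together form a bounded subset of $Y$.

\begin{proposition}
\label{prop:growth}
If $n$ is large and $y$ has depth $n$, then the operator norms of $\Pi$ on $H_y\otimes\C_p$ and $E_y\otimes\C_p$ satisfy
\[
\|\Pi\|_{H_y}\ll p^{2n},\qquad\|\Pi\|_{E_y}\gg p^{4n}.
\]
The constants are independent of $n$ and $y$.
\end{proposition}

\begin{proof}
Put $R=p^{2n}$, regarded as a real number. We have $T_n(a)=g^nT_0(a)$, where $g$ is diagonal with eigenvalues $p^{-1},p,1,1,1,1$. On every exterior power of $T_0(a)$ the maps $g^{\pm n}$ have norm at most $p^n$. With respect to $T_n(a)$ we therefore have
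\begin{equation}
\label{eq:upper}
\bigl\|\textstyle\bigwedge^kP\bigr\|\ll R\qquad(k=1,2,3).
\end{equation}
The case $k=3$ is the first assertion.

Apply Proposition~\ref{prop:orbit} to $T_pB\oplus E$. We obtain one tangent vector $\xi\in\Sym^2\Lie B_y\otimes\C_p$ and a map $\beta$ on each summand. The graded bundle of $T_pB$ is $(\Lie B)^\vee\oplus\Lie B$, and $\theta(\xi)(u,u')=(0,\xi u)$. Hence
\[
\beta P\beta^{-1}(u,u')=(0,u'+\xi u).
\]
Now \eqref{eq:upper} gives $\xi=O(R)$ and $\bigwedge^2\xi=O(R)$.

Let $\hat v$ be a multiple of $v$ of norm one in $\Lie B_y\otimes\C_p$. We claim that
\begin{equation}
\label{eq:rankone}
\xi=\lambda\hat v^2+O(1)\qquad\text{with }|\lambda|\asymp R.
\end{equation}
The vector $a_n=p^{-n}a$ lies in the self-dual lattice $T_n(a)$, so
\[
\|Pa_n\|\ge|\psi(Pa_n,a_n)|\gg R.
\]
Write $\beta(a_n)=(u,u')$, which is $O(1)$. The vector $u'+\xi u$ corresponds to $Pa_n$, so it equals $\mu\hat v$ with $|\mu|\asymp R$. Thus $\xi u=\mu\hat v+O(1)$, and $\|\xi\|\asymp R$ for large $n$. For any $u''=O(1)$ we have $\xi u''\wedge\xi u=O(R)$ and $\xi u''=O(R)$. It follows that $\xi u''\wedge\hat v=O(1)$. In an orthonormal basis beginning with $\hat v$, all rows of $\xi$ except the first are therefore $O(1)$. Since $\xi$ is symmetric, this proves \eqref{eq:rankone}.

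Finally, choose a lift $e=O(1)$. Since $\cE^{-2}$ is the lowest piece of $\cE$, the operator $\beta\Pi\beta^{-1}$ is $\exp(\theta(\xi))$ followed by the projection to $\cE^{-2}_y$. By \eqref{eq:rankone},
\[
\beta\Pi\beta^{-1}(e)=\tfrac12\theta(\xi)^2e=\tfrac12\lambda^2Q_y(\hat v)+O(R).
\]
We have $Q_y(\hat v)\gg1$ because $\fB^\circ$ is bounded in $\cP^\circ$. So $\|\Pi\|_{E_y}\gg R^2$ for large $n$.
\end{proof}

We can now prove the nonvanishing theorem. For Theorem B it will be essential that the modulus $p^r$ does not depend on $K'$.

\begin{theorem}
\label{thm:nonvanishing}
Let $N\subset H$ be negligible. There is an integer $r$ with the following property. For every finite extension $K'/K$ there are
\begin{enumerate}
\item an element $\sigma\in G_{K'}$ and a cycle $z$ of Ceresa type, and
\item a cycle $w$ algebraically equivalent to $\sigma z-z$, defined over a finite extension $L$ of $K$,
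\end{enumerate}
such that $\AJ(w)$ is nonzero in $H^1(L,H/(N+p^rH))$.
\end{theorem}

\begin{proof}
We may replace $N$ by its saturation. We may also enlarge $K$ so that $A$ is semistable, $\Lambda_0$ is $G_K$-stable, and the images of $G_K$ on $\Lambda_0\otimes\Z_p$, $\Lambda_0\otimes\Z_q$ and $\Lambda_0\otimes\Z_\ell$ are pro-$p$, pro-$q$ and pro-$\ell$ respectively. The joint image of any open subgroup of $G_K$ is then the product of its three images.

\textit{Step 1: choice of the depth.} By Bogomolov's theorem on homotheties \cite{Bogomolov}, some $\rho\in G_K$ acts on $T_pA$ as a scalar $\alpha$ of infinite order. We may assume that it acts trivially on $T_qA$ and $T_\ell A$. The cyclotomic character takes the value $\alpha^2$ at $\rho$, so $\rho$ acts on $H$ as $\alpha$. Let
\[
d=|\GL_6(\Z/3)|\cdot\deg(Y/M^\circ),\qquad h=v_p(\alpha^{d!}-1),
\]
where the degree is the largest size of a fiber. By Proposition~\ref{prop:growth} we can fix $n$ so that every $y$ of depth $n$ satisfies
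\begin{equation}
\label{eq:gap}
\|\Pi\|_{E_y}>p^{h+1}\|\Pi\|_{H_y}.
\end{equation}

\textit{Step 2: the cycles.} Let $K'$ be given. The group $G_{K'}$ does not act on $T_\ell A$ by scalars, since there are two distinct Hodge--Tate weights. Choose $\sigma\in G_{K'}$ that is not a scalar on $T_\ell A$ and is trivial on $T_pA$ and $T_qA$. Choose a primitive $a_\ell\in\Lambda_0\otimes\Z_\ell$ that is not an eigenvector of $\sigma$.

Since $\bigcap_j\ell^jT_j(a_\ell)=\Z_\ell\,a_\ell$, the element $\sigma$ moves some lattice $T_j(a_\ell)$ of the chain \eqref{eq:chain}. Take the least such $j$, so $j\geq1$. Both $T_j(a_\ell)$ and its image under $\sigma$ lie between $\ell T_{j-1}(a_\ell)$ and $\ell^{-1}T_{j-1}(a_\ell)$.

Let $\Lambda$ be the lattice equal to $T_n(a)$ at $p$, to $T_j(a_\ell)$ at $\ell$, and to $\Lambda_0$ elsewhere. Put $\Lambda'=\sigma\Lambda$. Then $\Lambda\neq\Lambda'$ and $\ell^2\Lambda\subset\Lambda'$. Alter both lattices at $q$ as in Lemma~\ref{lem:move}. We still have $\Lambda'=\sigma\Lambda$.

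Choose an identification of $A_\Lambda$ with a Jacobian, and take its conjugate under $\sigma$ for $A_{\Lambda'}$. Since all signs occur in $Y$, there is a point $y$ of depth $n$ inducing these two identifications. Then $c'_y$ is algebraically equivalent to $\sigma c_y$. Choose $m$ with $m\Lambda\subset H_1(A(\C),\Z)$ and with $v_p(m)$ depending only on $n$. Let $f:A_\Lambda\to A$ and $f'=\sigma f:A_{\Lambda'}\to A$ be the corresponding isogenies, and set
\[
z=f_*c_y,\qquad w=f'_*c'_y-f_*c_y .
\]
Then $w$ is algebraically equivalent to $\sigma z-z$.

\textit{Step 3: the field of definition.} Let $L_0$ be the fixed field of the stabilizer of $\Lambda$ and $\Lambda'$ in $G_K$. There are at most $d$ points of $Y$ equipped with an isomorphism from their quasi-isogeny to $A_\Lambda\dashrightarrow A_{\Lambda'}$. So $y$, this isomorphism, and $w$ are defined over an extension $L/L_0$ of degree at most $d$. The element $\rho$ fixes both lattices, hence $\rho^{d!}\in G_L$.

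The field $L_0$ is contained in the field generated by the $p^{2n}$-torsion of $A_{\Lambda_0}$ and its torsion of order prime to $p$. The latter torsion is tamely ramified at $\iota$, by semistability. The different of a tame extension contains $p$, and that of an extension of degree at most $d$ contains $p\cdot d!$. So the different of $\widehat L/\widehat K$ is bounded in terms of $n$ and $d$. By Lemma~\ref{lem:exponent} there is a $b$, independent of $K'$, such that $p^b$ kills $H^1(\widehat L,O(2))$.

\textit{Step 4: nonvanishing.} View $H_y$ as a lattice in $H\otimes\Q_p$, and choose $i$ depending only on $n$ with $p^iH\subset H_y$. Set
\[
r=b+i+3v_p(m),
\]
which is independent of $K'$. Let $\overline H_y$ be the image of $H_y$ in $(H/N)\otimes\Q_p$, and let $\bar\kappa_y\in H^1(L,\overline H_y)$ be the image of $\kappa_y$.

Suppose that $\AJ(w)$ vanishes in $H^1(L,H/(N+p^rH))$. Then it is divisible by $p^r$ in $H^1(L,H/N)$. The class $\AJ(w)$ is the image of $\kappa_y$ under $m^3:H_y\to H$. Applying $p^i:H\to H_y$, we see that $p^im^3\bar\kappa_y$ is divisible by $p^r$. Hence $\bar\kappa_y$ is the sum of a torsion class and a class divisible by $p^b$. The torsion of $H^1(L,\overline H_y)$ is a quotient of $H^0(L,\overline H_y\otimes\Q_p/\Z_p)$. This group is killed by $p^h$, because $\rho^{d!}\in G_L$. Therefore
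\[
p^h\bar\kappa_y\in p^bH^1(L,\overline H_y).
\]

Choose a basis of the line $H^3(\cO_A)$, scaled by a power of $p$, so that $\Pi$ defines a $G_{\widehat L}$-equivariant map $\omega:H_y\to O(2)$ with $1/p<\|\omega\|\le1$. It factors through $\overline H_y$, since $N$ is negligible. By Step~3, $p^h\omega_*\kappa_y=0$ in $H^1(\widehat L,O(2))$. This means that $p^h\omega$ extends to an equivariant map $E_y\to O(2)$. As $\C_p(2)$ has no invariants, an equivariant extension with values in $\C_p(2)$ is unique. So this one is $p^h$ times the functional defined by $\Pi$ on $E_y$. We conclude that $\|\Pi\|_{E_y}\le p^{h+1}\|\Pi\|_{H_y}$, which contradicts \eqref{eq:gap}.
\end{proof}

\section{Divisibility and torsion}
\label{sec:div}

Let $F=\Qb(A)$. In this section $H^{i,j}$ denotes motivic cohomology. Suppose we are given $G_K$-stable subgroups $I_s\subset H^3(F,\Z/p^s(2))$ for $s\ge1$, such that $I_{s+1}$ reduces into $I_s$. Let $N_s\subset H/p^s$ be the preimage of $I_s$, and put $N(I)=\varprojlim N_s\subset H$. We call a homologically trivial $1$-cycle $w$ with support $Z$ \textit{$I_s$-trivial} if $[w]$ has a lift to $H^3(A\setminus Z,\Z/p^s(2))$ whose restriction to $F$ lies in $I_s$.

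\begin{lemma}
\label{lem:criterion}
If $N(I)$ is negligible, then there is an $s$ with the following property. Let $\nu$ be a homomorphism from $\Griff^2(A)$ to an abelian group, equivariant for an open subgroup of $G_K$. Suppose that every cycle $w$ with $\nu(w)=0$ is $I_s$-trivial. Then $\nu$ takes infinitely many values on cycles of Ceresa type.
\end{lemma}

\begin{proof}
Let $r$ be given by Theorem~\ref{thm:nonvanishing} for $N(I)$. The groups $N_s$ are finite, so for some $s\ge r$ the image of $N_s$ in $H/p^r$ equals the image of $N(I)$.

If $\nu$ took finitely many values on cycles of Ceresa type, some $G_{K'}$ would fix all of these values. Take $\sigma,z,w,L$ as in the theorem. Then $\nu(w)=\sigma\nu(z)-\nu(z)=0$, so $w$ is $I_s$-trivial. The lifts of $[w]$ that restrict into $I_s$ form a $G_L$-stable coset of $N_s$. Hence $\AJ(w)$ vanishes in $H^1(L,(H/p^s)/N_s)$, and so in $H^1(L,H/(N(I)+p^rH))$. This contradicts the theorem.
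\end{proof}

For Theorem A we take $I_s=0$. The next lemma says that classes which die at the generic point modulo every power of $p$ have no $(3,0)$-component. Statements of this kind modulo $p$ are proved in \cite{BE} for ordinary reduction, and in \cite{FKW} for large $p$.

\begin{lemma}
\label{lem:coniveau}
If $I_s=0$ for all $s$, then $N(I)$ is negligible.
\end{lemma}

\begin{proof}
Fix an embedding $\tau:\Qb\to\C_p$. By Lemma~\ref{lem:symmetry}, it suffices to show that any $\gamma\in N(I)$ is killed by the Hodge--Tate map $H\to H^0(A_{\C_p},\Omega^3)(-1)$.

Choose an open subset $U$ of $A^{\mathrm{an}}_{\C_p}$ that is the generic fiber of $R=O\langle x_1^{\pm1},x_2^{\pm1},x_3^{\pm1}\rangle$. The restriction to $U$ of the Hodge--Tate image of $\gamma$ is the image $\omega$ of $\gamma$ in $H^3(U,\widehat\cO)\cong R[1/p]$. It is enough to show that $\omega=0$.

Given $s$, the class $\gamma$ modulo $p^s$ vanishes on a dense Zariski open subset of $A$. So there is an $f\in R$ of Gauss norm one such that it vanishes on the generic fiber $U'$ of $R'=R\langle1/f\rangle$. Let $R_\infty$ be obtained from $R$ by adjoining all $p$-power roots of the $x_i$ and completing. The map
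\[
H^3(\Z_p^3,R_\infty)\to H^3(U,\widehat\cO^+)
\]
is an almost isomorphism, and its source is the direct sum of $R$ and a module killed by $\zeta_p-1$. The same statements hold, compatibly, for $R'$ and $U'$ and modulo $p^s$. See \cite[Lemmas~5.5 and~5.6]{Scholze} and \cite[\S8]{BMS}.

It follows that $p\omega\in R$, and that $p^2\omega$ vanishes in $R'/p^s$. The map $R/p^s\to R'/p^s$ is injective, because the Gauss norm is multiplicative. So $p^2\omega\in p^sR$ for every $s$, and $\omega=0$.
\end{proof}

\begin{theorem}
\label{thm:modp}
Let $k$ be an algebraically closed field of characteristic zero. Let $X$ be a smooth connected projective variety over $k$ with a surjective morphism to an abelian threefold. Then $\CH^i(X)/p$ is infinite for every prime $p$ and every $i$ with $2\le i\le\dim X-1$.
\end{theorem}

\begin{proof}
If $G$ is an abelian group and $G/p$ is finite, then every $G/p^s$ is finite. So it suffices to prove infiniteness modulo some $p^s$.

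\textit{Case 1: $X=A$ is an abelian threefold and $k=\Qb$.} Take $I_s=0$, and let $s$ be given by Lemmas~\ref{lem:criterion} and~\ref{lem:coniveau}. Let $\nu$ be the natural map $\Griff^2(A)\to\CH^2(A)/p^s$. Suppose that $\nu(w)=0$. By the localization sequence
\[
H^{3,2}(A\setminus Z,\Z/p^s)\to\CH_1(Z)/p^s\to\CH^2(A)/p^s,
\]
the cycle $w$ lifts to the first group. The \'etale realization of this lift vanishes on $F$, because $H^{3,2}(F,\Z/p^s)=0$. So $w$ is $I_s$-trivial; this observation is from \cite{BE}. By Lemma~\ref{lem:criterion}, cycles of Ceresa type have infinitely many classes in $\CH^2(A)/p^s$.

\textit{Case 2: $X$ is an abelian threefold and $k$ is arbitrary.} Chow groups modulo $p^s$ do not change under extension of algebraically closed fields \cite{Lecomte}. So we may assume that $X$ is the geometric generic fiber of a polarized abelian scheme over a smooth variety over $\Qb$. Let $A$ be a closed fiber. Isogenies and their principal polarizations lift to an \'etale neighborhood of this closed point, and being a non-hyperelliptic Jacobian is an open condition in dimension $3$. The cycles $z$ in Theorem~\ref{thm:nonvanishing} therefore lie in the image of a specialization map $\CH^2(X)\to\CH^2(A)$. They already have infinitely many classes modulo $p^s$, so Case~1 applies.

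\textit{Case 3: the general case.} Let $f:X\to A$ be the surjection and $\eta$ an ample class on $X$. The maps $z\mapsto f^*z\cdot\eta^{i-2}$ and $u\mapsto f_*(u\cdot\eta^{\dim X-1-i})$ factor multiplication by some $m>0$ on $\CH^2(A)$ through $\CH^i(X)$. The group $\CH^2(A)[m]$ is finite by Merkurjev and Suslin \cite{MS}. So $m\CH^2(A)/pm\CH^2(A)$ is infinite by Case~2. It follows that $\CH^i(X)/pm$ is infinite, and the same argument applies to its $p$-primary part.
\end{proof}

This proves Theorem A. For Theorem B we multiply our cycles by a torsion line bundle on a Godeaux--Serre variety. We use the version of this construction for the group scheme $\mu_n$; compare \cite[\S2.2]{BMS}.

\begin{lemma}
\label{lem:godeaux}
Let $n=p^s$. There is a smooth projective threefold $S$ over a number field with $\pi_1(S(\C))=\Z/n$, such that $S$ has good reduction $S_\tau$ at every place $\tau$ of $\Qb$ above $p$ and $H^2(S_\tau,\cO)=0$.
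\end{lemma}

\begin{proof}
Let $\mu_n$ act on the projective space $\mathbb P$ of a representation that contains each character five times. The action is free outside a closed subset of codimension at least $5$ in every fiber. The quotient $\mathbb P/\mu_n$ is projective, and the image of the free locus is smooth.

Work over the localization at $p$ of a number ring in which $p$ is inert and has a large residue field. By Bertini's theorem, $\mathbb P/\mu_n$ contains a smooth complete intersection $S$ of relative dimension $3$ inside the image of the free locus. Its preimage $\widetilde S$ is a complete intersection in $\mathbb P$ and a $\mu_n$-torsor over $S$. The generic fiber of $\widetilde S$ is smooth and simply connected, which gives the fundamental group. Finally, $H^2(S_\tau,\cO)$ is a direct summand of $H^2(\widetilde S_\tau,\cO)=0$.
\end{proof}

\begin{theorem}
\label{thm:torsion}
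Let $A$ be an abelian threefold over $\Qb$ with good ordinary reduction at every place above $p$. There is a smooth projective threefold $S$ over $\Qb$ such that $\Griff^3(A\times S)[p]$ and $\CH^3(A\times S)[p]$ are infinite.
\end{theorem}

\begin{proof}
Choose a model of $A$ over a number field $K$ with good reduction above $p$. For a place $\tau$ of $\Qb$ above $p$, let $A_\tau$ be the reduction and $F_\tau$ its function field. The local ring $\cO_\tau\subset F$ at the generic point of $A_\tau$ is a valuation ring with divisible value group. Using the norm residue isomorphism \cite{Voevodsky}, we obtain a canonical specialization map
\[
\mathrm{sp}_\tau:H^3(F,\Z/p^s(3))=K^M_3(F)/p^s\to K^M_3(F_\tau)/p^s .
\]
Define $I_s$ by $I_s(1)=\bigcap_\tau\ker\mathrm{sp}_\tau$. This subgroup is $G_K$-stable.

We first show that $N(I)$ is negligible. Consider the map
\[
H(1)\to\varprojlim K^M_3(F_\tau)/p^s .
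\]
Inertia at $\tau$ acts trivially on the target. The target is torsion-free, since $K^M_3(F_\tau)$ has no $p$-torsion \cite{GL}. The map is nonzero, as in \cite{BE}. Indeed, lift a basis of $\Pic(A_\tau)[p]$ to $\Pic(A)[p]=H^1(A,\mu_p)$. The three Kummer classes specialize to functions whose logarithmic differentials form a basis of $H^0(A_\tau,\Omega^1)$, because $A_\tau$ is ordinary. So their product has nonzero specialization.

Thus $H/N(I)$ has a nonzero torsion-free quotient on which inertia at $\tau$ acts as on $\Z_p(-1)$. The summand $\C_p(-1)$ occurs only once in $H\otimes\C_p$, so it does not occur in $N(I)\otimes\C_p$. By Lemma~\ref{lem:symmetry}, $N(I)$ is negligible.

Let $s$ be given by Lemma~\ref{lem:criterion}, put $n=p^s$, and let $S$ be given by Lemma~\ref{lem:godeaux}. Let $\eta\in\Pic(S)[n]$ be a class generating $H^2(S(\C),\Z)_{\mathrm{tors}}=\Z/n$. Define
\[
\nu:\Griff^2(A)\to\CH^3(A\times S)/n,\qquad\nu(w)=w\times\eta .
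\]
We claim that $\nu(w)=0$ implies that $w$ is $I_s$-trivial.

The class of $\eta$ has order $n$ in $H^2(S,\Z/n(1))$. By Poincar\'e duality there is a $\gamma\in H^4(S,\Z/n(3))$ such that $\int_S\eta\cup\gamma$ is our generator of $\Z/n(1)$. Since $\dim S=3$, Suslin's theorem \cite{Suslin} identifies this \'etale cohomology group with $H^{4,3}(S,\Z/n)$. On the other hand,
\begin{equation}
\label{eq:vanish}
H^{4,3}(S_\tau,\Z/n)=0\qquad\text{for all }\tau.
\end{equation}
It suffices to check this with $\Z/p$ coefficients. By \cite{GL} the group is then $H^1_{\mathrm{Zar}}(S_\tau,\Omega^3_{\log})$, which injects into the corresponding \'etale cohomology group. If $\mathrm C$ is the Cartier operator, then $1-\mathrm C$ is surjective on $H^0(S_\tau,\Omega^3)$, since the ground field is algebraically closed. So the \'etale group injects into $H^1(S_\tau,\Omega^3)=H^2(S_\tau,\cO)^\vee=0$.

Now suppose that $\nu(w)=0$, and let $U$ be the complement of the support $Z$ of $w$. By localization there is a class $u\in H^{5,3}(U\times S,\Z/n)$ whose boundary along $Z\times S$ is $w\times\eta$. Put
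\[
u'=\mathrm{pr}_{U*}(u\cdot\gamma)\in H^{3,3}(U,\Z/n).
\]
By the projection formula and the choice of $\gamma$, the \'etale realization of $u'$ is a lift of $[w]$, up to the Tate twist and a sign.

It remains to see that $\mathrm{sp}_\tau(u')=0$ for every $\tau$. We use motivic cohomology over discrete valuation rings, with its products and localization sequences \cite{Spitzweck}. A residue is multiplied by the ramification index under extension of the ring, so it dies modulo $n$ after a sufficiently ramified extension of the number field. Hence $u|_{S_F}$ extends to the model of $S$ over $\cO_\tau$, and $\gamma$ extends to the model of $S$ over the valuation ring of $\tau$. The pushforward of the product of these extensions is an extension of $u'|_F$ to $\cO_\tau$, and its restriction to $F_\tau$ is $\mathrm{sp}_\tau(u')$. This restriction is zero, because the extension of $\gamma$ vanishes on $S_\tau$ by \eqref{eq:vanish}. This proves the claim.

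By Lemma~\ref{lem:criterion}, the cycles $z\times\eta$, for $z$ of Ceresa type, have infinitely many classes in $\CH^3(A\times S)/n$. They are homologically trivial and killed by $n$. So $\Griff^3(A\times S)[n]$ and $\CH^3(A\times S)[n]$ are infinite. An abelian group with infinite $p^s$-torsion has infinite $p$-torsion.
\end{proof}

\noindent Theorem B follows by taking $A$ to be the cube of an elliptic curve over $\Q$ with good ordinary reduction at $p$.

\end{document}
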